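\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Does the Noise Determine the Wave?]{Does the Noise Determine the
Solution of the Stochastic Wave Equation?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the equation
\begin{equation*}
\partial_t^2u(t,x)=\partial_x^2u(t,x)+g(u(t,x))\dot{W}(t,x)
\end{equation*}
on the real line, where $\dot W$ is space-time white noise and $g$ has a
concave modulus of continuity $\rho$. We prove the following.

(i) If $\int_0^1dr/\rho(r)=\infty$, there is a pathwise unique strong solution.

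(ii) If $\int_0^1dr/\rho(r)<\infty$, then for some $g$ with modulus $\rho$ and
$1\leq g\leq2$, pathwise uniqueness fails and no strong solution exists.

(iii) If $\int_0^1dr/\rho(r)<\infty$, $g(u)=\rho(|u|)$ and the initial data
vanish, then uniqueness in law fails.

In particular, the critical H\"older exponent for pathwise uniqueness is $1$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A basic question about a stochastic equation is whether two solutions with the
same noise and the same initial data must coincide. This property is called
pathwise uniqueness. Take the scalar equation
\begin{equation*}
dX=g(X)\,dB,
\end{equation*}
where $B$ is a Brownian motion and
\begin{equation}
\label{eq:modulus}
|g(y)-g(y')|\leq\rho(|y-y'|),\qquad y,y'\in\R.
\end{equation}
Yamada and Watanabe \cite{yw71} proved pathwise uniqueness when
$\int_0^1\rho(r)^{-2}dr=\infty$. This admits coefficients which are H\"older
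continuous of order $1/2$, and so it is much weaker than Osgood's condition
$\int_0^1\rho(r)^{-1}dr=\infty$ for ordinary differential equations. Barlow
\cite{bar82} showed that below order $1/2$ there may be no strong solution, even
when $g$ is bounded away from $0$.

For the heat equation with the noise term $g(u)\dot W$, the critical exponent is
$3/4$. Mytnik and Perkins \cite{mp11} proved pathwise uniqueness above $3/4$,
and Mueller, Mytnik and Perkins \cite{mmp14} disproved it for $g(u)=|u|^\gamma$
with $\gamma<3/4$. Recent preprints treat the exponent $3/4$ itself
\cite{lxy26}, and uniqueness in law below $3/4$ for nondegenerate $g$
\cite{han26}.

Gomez, Lee, Mueller, Neuman and Salins \cite{glmns17} raised the problem of
finding the critical exponent for the wave equation. As a model they studied
the ordinary stochastic equation $\ddot X=|X|^\gamma\dot B$. They found
nonuniqueness from zero data for every $\gamma<1$, and uniqueness from nonzero
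data for $\gamma>1/2$. For the wave equation itself, on an interval, Han
\cite{han24} proved uniqueness in law when $g$ is nondegenerate and H\"older
continuous of order greater than $3/4$. He did not treat pathwise uniqueness.
To our knowledge, it has not been decided for any $\gamma\in(0,1)$ whether
H\"older continuity of order $\gamma$ implies pathwise uniqueness for the wave
equation.

We show that it never does. More precisely, Osgood's condition is the exact
condition on $\rho$, and it remains so if $g$ is required to be bounded away
from $0$.

Our equation is
\begin{align}
\label{eq:wave}
\partial_t^2u(t,x)&=\partial_x^2u(t,x)+g(u(t,x))\dot W(t,x),\\
u(0,x)&=u_0(x),\qquad \partial_tu(0,x)=u_1(x),\nonumber
\end{align}
for $t\geq0$ and $x\in\R$, where $\dot W$ is space-time white noise. The
backwards light cone of a point $(t,x)$ is
\begin{equation*}
\LL(t,x)=\{(s,y):0\leq s\leq t,\ |y-x|\leq t-s\}.
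\end{equation*}
The following conditions are in force throughout.

\medskip
\noindent\textbf{Assumptions}
\begin{enumerate}
\item[(i)] $u_0$ and $u_1$ are nonrandom, bounded and continuous.
\item[(ii)] $\rho$ is a \emph{modulus}: a continuous, concave, nondecreasing
function on $[0,\infty)$ with $\rho(0)=0$ and $\rho(r)>0$ for $r>0$.
\end{enumerate}
\medskip

Let
\begin{equation*}
I(r)=\int_0^r\frac{ds}{\rho(s)}.
\end{equation*}
When $I(1)<\infty$, we write $Y$ for the inverse function of $I$. Our first
theorem is a routine Osgood argument, included to show that the other two are
sharp.

\begin{theorem}
\label{th:unique}
If $I(1)=\infty$ and $g$ satisfies \eqref{eq:modulus}, then \eqref{eq:wave} has
a strong solution and pathwise uniqueness holds.
\end{theorem}

\begin{theorem}
\label{th:elliptic}
If $I(1)<\infty$, there is a function $g:\R\to[1,2]$, satisfying
\eqref{eq:modulus} and H\"older continuous of every order less than $1$, such
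that the following hold for all $u_0,u_1$.
\begin{enumerate}
\item[(a)] There are two solutions $u,v$ of \eqref{eq:wave} with the same noise
such that, almost surely, every cone $\LL(t,x)$ with $t>0$ contains a point
where $u\neq v$.
\item[(b)] All solutions have the same law. If $u$ is any solution, $t>0$ and
$x\in\R$, then $u(t,x)$ is not a measurable function of $W$. In particular,
there is no strong solution.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{th:degenerate}
Suppose that $I(1)<\infty$ and $g(y)=\rho(|y|)$. If $u_0=u_1=0$ on some
interval, then both uniqueness in law and pathwise uniqueness fail. If
$u_0=u_1=0$ everywhere, there is a solution $v$ which almost surely does not
vanish identically on any cone $\LL(t,x)$ with $t>0$, and for some $c>0$,
\begin{equation*}
\tfrac12Y(ct)^2\leq\E\big[v(t,x)^2\big]\leq Y(t)^2,\qquad 0\leq t\leq1,\ x\in\R.
\end{equation*}
\end{theorem}

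Theorem \ref{th:degenerate} covers $g(u)=|u|^\gamma$ for all $0<\gamma<1$, with
$Y(t)=((1-\gamma)t)^{1/(1-\gamma)}$. A modulus equal to $r(\log(1/r))^\beta$
near $0$ guarantees pathwise uniqueness if and only if $\beta\leq1$. An explicit
coefficient with properties (a) and (b) is
\begin{equation}
\label{eq:example}
g(y)=1+\sum_{j=1}^\infty4^j\dist\big(y,16^{-j^2}\mathbf{Z}\big).
\end{equation}

Our starting point is an idea of Lin and Mueller \cite{lm19}, who asked whether
the wave equation with drift $u^{-\alpha}$ can hit zero. In place of a
comparison principle, they used the fact that the drift term is the integral of
a positive function over $\LL(t,x)$, and so decreases as the cone shrinks.
Information at the tip then bounds the solution throughout the cone, and this
bound can be fed back into the integrand.

Equation \eqref{eq:wave} has no drift, but for two solutions $u,v$ the quantity
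\begin{equation*}
Q(t,x)=\frac14\iint_{\LL(t,x)}\big(g(v)-g(u)\big)^2\,dy\,ds
\end{equation*}
has the same monotonicity. We work with approximations for which it is the
quadratic variation of $v-u$ along both sides of the cone. Heuristically, when
$Q(t,x)$ is about $\lambda^2$, the integrand is at most of order
$\rho(\lambda)^2$, so its mass must be spread over an area of order at least
$\lambda^2/\rho(\lambda)^2$. Projecting onto the two sides, we find that $|v-u|$
is of order $\lambda$ on a length at least $\lambda/\rho(\lambda)$ of one of
them. This makes $\sqrt Q$ grow at rate $\rho(\sqrt Q)$, so that it leaves $0$
when $I(1)<\infty$. Lemma \ref{lem:layer} is the rigorous form of this argument.

Section \ref{sec:tech} contains definitions and standard tools. Theorems
\ref{th:unique}, \ref{th:elliptic} and \ref{th:degenerate} are proved in
Sections \ref{sec:unique}, \ref{sec:elliptic} and \ref{sec:degenerate}. The
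appendix transfers Han's theorem to the real line.

Our results classify moduli, not individual coefficients. In particular, they
do not decide whether pathwise uniqueness holds for $g(u)=|u|^\gamma$ with
$u_0=1$ and $u_1=0$. The model in \cite{glmns17} suggests that it may hold for
$\gamma>1/2$.

\section{Technicalities}
\label{sec:tech}

\subsection{Solutions and Their Moments}

We use the stochastic integral of Walsh \cite{wal86}. Let
\begin{equation*}
w(t,x)=\frac12\big(u_0(x+t)+u_0(x-t)\big)+\frac12\int_{x-t}^{x+t}u_1(y)\,dy.
\end{equation*}
A \emph{solution} of \eqref{eq:wave} consists of a probability space with a
filtration $(\mathcal F_t)$, an $(\mathcal F_t)$-white noise $W$, and a
continuous adapted random field $u$ such that
\begin{equation}
\label{eq:mild}
u(t,x)=w(t,x)+\frac12\iint_{\LL(t,x)}g(u(s,y))\,W(dy\,ds)
\end{equation}
almost surely for each $(t,x)$. It is \emph{strong} if $u$ is adapted to the
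completed filtration of $W$. Two solutions \emph{with the same noise} share the
space, the filtration and $W$. For Lipschitz $g$, Picard iteration gives a
pathwise unique strong solution; see \cite[Chapter III]{wal86}.

We write $\|\cdot\|_p$ for the $L^p(\PP)$ norm, and set
\begin{equation*}
\ell(r)=r/\rho(r).
\end{equation*}
By concavity, $\rho(kr)\leq k\rho(r)$ for $k\geq1$, and $\ell$ is nondecreasing.
We will also use
\begin{equation}
\label{eq:rho-facts}
\sum_{n=0}^\infty\ell(2^{-n}r)\leq2I(r),\qquad
\|\rho(|X|)\|_2\leq\sqrt2\,\rho(\|X\|_2).
\end{equation}
The first bound follows from $\ell(r)\leq2\int_{r/2}^rds/\rho(s)$. The second
follows from $\rho(|X|)\leq\rho(r)\max(1,|X|/r)$ with $r=\|X\|_2$.

\begin{lemma}
\label{lem:moments}
Suppose that $|g(y)|\leq C_0(1+|y|)$, $p\geq2$ and $T>0$. For any solution $u$,
the field $N=u-w$ satisfies
\begin{equation*}
\|u(t,x)\|_p\leq C,\qquad
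\|N(t,x)-N(t',x')\|_p^2\leq C\big(|t-t'|+|x-x'|\big)
\end{equation*}
for $t,t'\leq T$ and $x,x'\in\R$. The constant depends only on
$C_0,p,T,u_0,u_1$.
\end{lemma}

\begin{proof}
Fix a cone $\LL(T,x_0)$, and let $\tau_n$ be the first time at which $|u|\geq n$
somewhere in it. Let $\phi_n(t)$ be the supremum of
$\|u(t,x)\one(t<\tau_n)\|_p^2$ over $|x-x_0|\leq T-t$. The inequalities of
Burkholder and Minkowski give $\phi_n(t)\leq C+C\int_0^t\phi_n(s)\,ds$, where $C$
does not depend on $n$ or $x_0$. Gronwall's and Fatou's lemmas give the first
bound. The second follows from Burkholder's inequality, because the symmetric
difference of the two cones has area at most $C(|t-t'|+|x-x'|)$.
\end{proof}

The same proof applies, uniformly in $\ep\in[0,1]$, if we add a term
$\ep\dot W'$ to \eqref{eq:wave}, where $W'$ is a second white noise.

\subsection{Martingales along Characteristics}

Let $a=t+x$ and $b=t-x$, so that $dx\,dt=\frac12da\,db$. Square brackets will
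indicate these coordinates: $f[a,b]=f(\frac{a+b}2,\frac{a-b}2)$. Then
\begin{equation*}
\LL[a,b]=\{[a',b']:a'\leq a,\ b'\leq b,\ a'+b'\geq0\}.
\end{equation*}
Let $W,W'$ be independent white noises. Call a random field $f$ \emph{causal} if
each $f(t,x)$ is measurable with respect to the completed $\sigma$-field
generated by $W,W'$ in $\LL(t,x)$. The next fact goes back to Cairoli and Walsh
\cite{cw75}.

\begin{lemma}
\label{lem:char}
Let $f,f'$ be causal fields which are continuous both almost surely and in
$L^2(\PP)$, and let
\begin{equation*}
N(t,x)=\iint_{\LL(t,x)}f\,dW+\iint_{\LL(t,x)}f'\,dW'.
\end{equation*}
Then $N$ is causal. For fixed $b$, the process $N[a,b]$, $a\geq-b$, is a
continuous martingale starting at $0$, with quadratic variation
$\iint_{\LL[a,b]}(f^2+f'^2)\,dy\,ds$. The same holds with $a$ and $b$
interchanged.
\end{lemma}

\begin{proof}
Let $\mathcal G_a$ be generated by the two noises in $\{t+x\leq a\}$. They are
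white noises for this filtration, with $a$ as the time variable. Take a grid of
small squares in the $[a,b]$ coordinates. On each square contained in
$\LL[a,b]$, replace $f$ and $f'$ by their values at the corner with the smallest
coordinates, and elsewhere replace them by $0$.

By causality, these step functions are predictable both for $(\mathcal F_t)$ and
for $(\mathcal G_a)$, and their integrals in the two filtrations are the same
finite sums. These sums depend only on the noise in $\LL[a,b]$. Letting the mesh
tend to $0$, we see that $N$ is causal and equals the Walsh integral for
$(\mathcal G_a)$. That integral has the stated properties.
\end{proof}

Applying Lemma \ref{lem:char} to the Picard iterates shows that the solution is
causal when the coefficient is Lipschitz, with or without the term $\ep\dot W'$.
We use the lemma only in this case.

\subsection{Uniqueness in Law}

\begin{prop}
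\label{prop:law}
Suppose that $1\leq g\leq2$ and that $g$ is H\"older continuous of order
$\gamma\in(3/4,1)$. Then the joint law of $(u,W)$ is the same for all solutions
of \eqref{eq:wave}.
\end{prop}

This is the version for the real line of the theorem of Han \cite{han24}. It is
needed only for Theorem \ref{th:elliptic}(b), and its proof is in the appendix.

\section{Proof of Theorem \ref{th:unique}}
\label{sec:unique}

Assume \eqref{eq:modulus}, for the moment with no condition on $I$. Let $\ep>0$,
and let $u,v$ be solutions with the same noise and data, but with coefficients
$g_1,g_2$ such that $|g_i-g|\leq\ep$. Put
\begin{equation*}
m(t)=\sup_{s\leq t,\,x\in\R}\|u(s,x)-v(s,x)\|_2,\qquad f(t)=\rho(m(t))+2\ep.
\end{equation*}
These are finite by Lemma \ref{lem:moments}. By \eqref{eq:rho-facts}, we have
$\|g_1(u)-g_2(v)\|_2\leq\sqrt2f(s)$ at time $s$. Since $f$ is nondecreasing, the
It\^o isometry gives
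\begin{equation*}
m(t)^2\leq\int_0^t(t-s)f(s)^2ds\leq\int_0^tf(s)\int_s^tf(r)\,dr\,ds
=\frac12\Big(\int_0^tf(s)\,ds\Big)^2.
\end{equation*}
Thus $\phi(t)=\int_0^tf(s)\,ds$ satisfies $m\leq\phi$ and
$\phi'\leq\rho(\phi)+2\ep$ almost everywhere. Therefore
\begin{equation}
\label{eq:bihari}
\int_0^{m(t)}\frac{dr}{\rho(r)+2\ep}\leq t.
\end{equation}
If $g_1=g_2=g$, we may let $\ep\to0$ to obtain
\begin{equation}
\label{eq:upper}
I(m(t))\leq t.
\end{equation}

Now suppose that $I(1)=\infty$. Then \eqref{eq:upper} forces $m(t)=0$, which is
pathwise uniqueness. For existence, mollify $g$ to get Lipschitz functions
$g_\ep$ with $|g_\ep-g|\leq\ep$. By \eqref{eq:bihari}, the corresponding strong
solutions are Cauchy in $L^2(\PP)$ as $\ep\to0$, uniformly on $[0,T]\times\R$ for
each $T$. The limit is adapted to $W$, has a continuous version by Lemma
\ref{lem:moments} and Kolmogorov's criterion, and satisfies \eqref{eq:mild} by
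\eqref{eq:rho-facts}. \qed

\section{Proof of Theorem \ref{th:elliptic}}
\label{sec:elliptic}

\subsection{Outline and Preliminaries}

As in \cite{bar82}, we use a coefficient whose increments are comparable to its
modulus near every point and at every small scale. For an integer $\kappa\geq1$
and $z\neq0$, define the closed set
\begin{equation*}
H_z=\Big\{y:\ |g(y+z')-g(y)|\geq\frac{\rho(|z|)}{\kappa}
\text{ whenever }|z'-z|\leq\frac{|z|}{\kappa}\Big\}.
\end{equation*}
We say that $g$ is \emph{$\rho$-rough} if it satisfies \eqref{eq:modulus} and
there is a $\kappa$ with the following property: for $0<|z|\leq1/\kappa$, every
interval of length $\kappa|z|$ has a subinterval of length $|z|/\kappa$ contained
in $H_z$.

Our main estimate also gives Theorem \ref{th:degenerate}, so we treat two cases
together. In both, $I(1)<\infty$.

\medskip
\noindent\textbf{Case A.} $g$ is $\rho$-rough, $1\leq g\leq2$, and
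$\rho(r)\leq Cr^{3/4}$ for $r\leq1$. All points $(t,x)$ with $0<t\leq1$ are
called \emph{admissible}.

\medskip
\noindent\textbf{Case B.} $g(y)=\rho(|y|)$. A point $(t,x)$ with $0<t\leq1$ is
\emph{admissible} if $u_0=u_1=0$ on $[x-t,x+t]$.

\medskip
Condition \eqref{eq:modulus} holds in Case B as well, since $\rho$ is
subadditive.

\begin{prop}
\label{prop:sep}
In either case, there are two solutions $u,v$ of \eqref{eq:wave} with the same
noise, and a constant $C$, such that
\begin{equation}
\label{eq:sep}
\PP\bigg(\frac14\iint_{\LL(t,x)}\big(g(v)-g(u)\big)^2dy\,ds<\lambda^2\bigg)
\leq\frac{C\,I(\lambda)}{t}
\end{equation}
for all admissible $(t,x)$ and all $0<\lambda\leq1$. In Case B, $u=0$ on
$\LL(t,x)$ for all admissible $(t,x)$.
\end{prop}

We will prove this estimate for two slightly different equations, uniformly in
the size of the difference, and then pass to the limit. This is a familiar route
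to nonuniqueness; see for instance \cite{mmp14,hcr26}. Afterwards we construct a
rough coefficient.

\subsection{The Perturbed Equation}

For $0<\ep\leq1$, choose a Lipschitz function $g_\ep$ with $|g_\ep-g|\leq\ep$. In
Case A we mollify $g$, so that $1\leq g_\ep\leq2$. In Case B we take
$g_\ep=(g-\ep)_+$, so that $g_\ep(0)=0$. Let $W,W'$ be independent white noises,
and let $u_\ep,v_\ep$ be the causal solutions of
\begin{align*}
u_\ep(t,x)&=w(t,x)+\frac12\iint_{\LL(t,x)}g_\ep(u_\ep)\,dW,\\
v_\ep(t,x)&=w(t,x)+\frac12\iint_{\LL(t,x)}g_\ep(v_\ep)\,dW
 +\frac\ep2W'(\LL(t,x)).
\end{align*}
In Case B, Picard iteration shows that $u_\ep=0$ on the cone of any admissible
point. Define
\begin{gather*}
Z=v_\ep-u_\ep,\qquad
q=\frac18\Big(\big(g_\ep(v_\ep)-g_\ep(u_\ep)\big)^2+\ep^2\Big),\\
Q[a,b]=\iint_{\LL[a,b]}q[a',b']\,da'\,db'.
\end{gather*}
Since $|g_\ep-g|\leq\ep$,
\begin{equation}
\label{eq:q}
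\frac1{64}\big(g(v_\ep)-g(u_\ep)\big)^2\leq q\leq2\rho(|Z|)^2+2\ep^2.
\end{equation}
The function $Q$ is increasing in each of $a$ and $b$, with
\begin{equation}
\label{eq:dQ}
\partial_aQ[a,b]=\int_{-a}^bq[a,b']\,db',\qquad
\partial_bQ[a,b]=\int_{-b}^aq[a',b]\,da'.
\end{equation}
By Lemma \ref{lem:char}, along each line on which $a$ or $b$ is constant, $Z$ is
a continuous martingale starting at $0$ whose quadratic variation is $Q$.

Fix an admissible point. After a translation in $x$, we may take it to be
$(T,0)$ with $T\leq1$. Its cone is the triangle
\begin{equation*}
\TT=\{[a,b]:a\leq T,\ b\leq T,\ a+b\geq0\}.
\end{equation*}
We write $|\cdot|$ for length, and for area in the $[a,b]$ coordinates; thus
$|\TT|=2T^2$. In the next four lemmas, $0<\lambda\leq1$, and constants do not
depend on $\ep$, $\lambda$, $T$, the line under consideration, or the initial
data.

\subsection{A Regularity Lemma}

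For $b\in[-T,T]$, let
\begin{equation*}
\Lambda(b)=\{a\in[-b,T]:Q[a,b]\leq\lambda^2\}.
\end{equation*}
This is an interval with left endpoint $-b$. Let $K(b)$ be the least integer
$k\geq1$, or $\infty$ if there is none, such that
\begin{equation}
\label{eq:K1}
|Z[a,b]-Z[a',b]|\leq k\lambda
\bigg(\frac{|Q[a,b]-Q[a',b]|}{\lambda^2}\bigg)^{1/4}
\quad\text{for }a,a'\in\Lambda(b)
\end{equation}
and
\begin{equation}
\label{eq:K2}
\int_{\Lambda(b)}\one\big(|Z[a,b]|<\lambda/k\big)\,\partial_aQ[a,b]\,da
\leq\frac{\lambda^2}{32}.
\end{equation}
This is a jointly measurable function of $b$ and the sample point. Taking $a'=-b$
in \eqref{eq:K1} gives
\begin{equation}
\label{eq:K3}
|Z[a,b]|\leq K(b)\lambda\qquad\text{for }a\in\Lambda(b).
\end{equation}

\begin{lemma}
\label{lem:K}
For each $p\geq1$ we have $\E[K(b)^p]\leq C_p$.
\end{lemma}

\begin{proof}
By \cite[Theorem V.1.7]{ry99}, on an extension of the probability space there is
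a standard Brownian motion $B$ with $Z[a,b]=\lambda B(Q[a,b]/\lambda^2)$. If
\eqref{eq:K1} fails, then the $1/4$-H\"older constant of $B$ on $[0,1]$ exceeds
$k$. This constant has moments of all orders. If \eqref{eq:K2} fails, then
$V=\int_0^1\one(|B(s)|<1/k)\,ds$ exceeds $1/32$. The transition density of $B$ at
time $s$ is at most $(2\pi s)^{-1/2}$, so the Markov property gives
$\E[V^n]\leq n!\,(2/k)^n$. Hence $\PP(K(b)>k)\leq C_nk^{-n}$ for every $n$.
\end{proof}

\subsection{Two Averaging Lemmas}

In Case A, $g(v_\ep)-g(u_\ep)$ can vanish where $Z$ does not. However, $u_\ep$
moves much faster than $Z$, and the next lemma shows that it spends a positive
proportion of its time in each set $H_z$.

\begin{lemma}
\label{lem:visit}
In Case A there is a constant $C_1$ such that, for $0<|z|\leq1/\kappa$, the
random variable
\begin{equation*}
\Xi_z(b)=\sup_J\Big(|J|-C_1\int_J\one\big(u_\ep[a,b]\in H_z\big)\,da\Big)
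\end{equation*}
satisfies $\|\Xi_z(b)\|_8\leq C|z|^{1/2}$. The supremum is over all intervals
$J\subset[-b,T]$, including the empty one.
\end{lemma}

\begin{proof}
Let $h=|z|$ and $a(s)=h\sqrt s-b$ for $s\geq0$, and put
\begin{equation*}
X(s)=h^{-1}(u_\ep-w)[a(s),b],\qquad\mathcal H_s=\mathcal G_{a(s)}.
\end{equation*}
By Lemma \ref{lem:char}, the quadratic variation of $(u_\ep-w)[a,b]$ has
$a$-derivative $\frac18\int_{-a}^bg_\ep(u_\ep[a,b'])^2db'$, which lies between
$(a+b)/8$ and $(a+b)/2$. So $X$ is a continuous $(\mathcal H_s)$-martingale whose
quadratic variation has derivative $\alpha(s)\in[1/16,1/4]$.

We first use a standard barrier argument. Let $\delta=1/(4\kappa)$, let
$0\leq m\leq\kappa$, and set $\psi(y)=(\delta^2-y^2)_+^3$. Where
$p=\delta^2-y^2>0$, we have
\begin{align*}
\frac\alpha2\psi''-m\psi'&=12\alpha\delta^2p-(15\alpha-6my)p^2\\
&\geq\frac34\delta^2p-6p^2\geq-12\delta^{-2}p^3.
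\end{align*}
By It\^o's formula, for each $s_0$ the process
$e^{12r/\delta^2}\psi(X(s_0+r)-X(s_0)-mr)$, $r\geq0$, is a submartingale.
Comparing $r=0$ with $r=1$, we find that for $s\geq1$,
\begin{equation}
\label{eq:support}
\PP\big(|X(s)-X(s-1)-m|<\delta\,\big|\,\mathcal H_{s-1}\big)
\geq c_0:=e^{-12/\delta^2}.
\end{equation}

Write $u_\ep[a(s),b]=y_0+h(X(s)-X(s-1))$, where $y_0=w[a(s),b]+hX(s-1)$ is
$\mathcal H_{s-1}$-measurable. By roughness, the set
$\{r\in[0,\kappa]:y_0+hr\in H_z\}$ contains an interval of length $4\delta$. It
therefore contains one of the finitely many intervals
$(2i\delta,2(i+1)\delta)\subset[0,\kappa]$ with $i$ an integer. So
\eqref{eq:support} gives
\begin{equation}
\label{eq:hitH}
\PP\big(u_\ep[a(s),b]\in H_z\,\big|\,\mathcal H_{s-1}\big)\geq c_0.
\end{equation}

Now divide the line into blocks $J_j=[a(2j),a(2j+2)]$, $j\geq0$, and let
\begin{equation*}
V_j=\int_{J_j}\one\big(u_\ep[a,b]\in H_z\big)\,da.
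\end{equation*}
Each block has length at most $\sqrt2h$, and $[a(2j+1),a(2j+2)]$ makes up at
least a quarter of $J_j$. By \eqref{eq:hitH},
$\E[V_j\mid\mathcal H_{2j}]\geq c_0|J_j|/4$.

Consider only the blocks contained in $[-b,T]$, and let $V^*$ be the largest
absolute value of a partial sum of the martingale differences
$V_j-\E[V_j\mid\mathcal H_{2j}]$. These differences are bounded by $|J_j|$, and
$\sum|J_j|^2\leq2\sqrt2h$. Burkholder's inequality gives
$\|V^*\|_8\leq Ch^{1/2}$. Summing over the blocks contained in an interval $J$,
we get
\begin{equation*}
\int_J\one\big(u_\ep[a,b]\in H_z\big)\,da\geq\frac{c_0}4\big(|J|-3h\big)-2V^*.
\end{equation*}
The lemma follows with $C_1=4/c_0$.
\end{proof}

\begin{lemma}
\label{lem:average}
In either case, there are random variables $\Xi(b)\geq0$, jointly measurable in
$b$ and the sample point, such that $\|\Xi(b)\|_4\leq C\ell(\lambda)^2$ and the
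following holds. If $K(b)<\infty$ and $a\in\Lambda(b)$, then
\begin{equation}
\label{eq:average}
\Big|\Big\{a'\in[-b,a]:|Z[a',b]|\geq\frac{\lambda}{K(b)}\Big\}\Big|
\leq\frac{CK(b)^2}{\rho(\lambda)^2}\,\partial_bQ[a,b]+\Xi(b).
\end{equation}
\end{lemma}

\begin{proof}
We work on the event $\{K(b)=k\}$. In Case B we have $u_\ep=0$ on $\TT$. By
\eqref{eq:q}, wherever $|Z|\geq\lambda/k$ we have
$64q\geq\rho(\lambda/k)^2\geq\rho(\lambda)^2/k^2$. So \eqref{eq:dQ} gives
\eqref{eq:average} with $\Xi(b)=0$.

We turn to Case A. If $k\lambda>1/\kappa$, set $\Xi(b)=2$. Then
\eqref{eq:average} is trivial, and $\Xi(b)\leq2(\kappa k\lambda)^{1/2}$.
Otherwise, let
\begin{equation*}
\eta=\frac{\lambda}{2\kappa k},\qquad n_k=(2\kappa k^2)^4,\qquad
\mathcal Z_k=\{z\in\eta\mathbf Z:\lambda/k\leq|z|\leq k\lambda\},
\end{equation*}
and set $\Xi(b)=n_k\max_{z\in\mathcal Z_k}\Xi_z(b)$.

Split $[-b,a]$ into $n_k$ intervals, on each of which $Q[\cdot,b]$ increases by at
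most $\lambda^2/n_k$. By \eqref{eq:K1}, the oscillation of $Z[\cdot,b]$ on each of
them is at most $\eta$. Let $J$ be one of these intervals which contains a point
where $|Z|\geq\lambda/k$. Round the value of $Z$ at that point towards $0$ to a
multiple $z$ of $\eta$. Since $\lambda/k$ is a multiple of $\eta$, \eqref{eq:K3}
shows that $z\in\mathcal Z_k$. Also, $|Z-z|\leq2\eta\leq|z|/\kappa$ throughout
$J$.

At the points of $J$ where $u_\ep\in H_z$, it follows from \eqref{eq:q} that
\begin{equation*}
64q\geq\frac{\rho(|z|)^2}{\kappa^2}\geq\frac{\rho(\lambda)^2}{\kappa^2k^2}.
\end{equation*}
By the definition of $\Xi_z(b)$,
\begin{equation*}
|J|\leq\frac{Ck^2}{\rho(\lambda)^2}\int_Jq[a',b]\,da'+\Xi_z(b).
\end{equation*}
Summing over these intervals gives \eqref{eq:average}.

The set $\mathcal Z_k$ has at most $4\kappa k^2$ elements. So H\"older's
inequality and Lemmas \ref{lem:K} and \ref{lem:visit} give
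\begin{equation*}
\|\Xi(b)\|_4\leq C\sum_{k=1}^\infty\PP(K(b)=k)^{1/8}\,k^{10}(k\lambda)^{1/2}
\leq C\lambda^{1/2}.
\end{equation*}
Finally, $\lambda^{1/2}\leq C\ell(\lambda)^2$, because
$\rho(\lambda)\leq C\lambda^{3/4}$.
\end{proof}

By symmetry, Lemmas \ref{lem:K} and \ref{lem:average} also hold for the lines on
which $a$ is constant. We denote the corresponding random variables by
$\hat K(a)$ and $\hat\Xi(a)$.

\subsection{The Backwards Light Cone}

We now bound the area of the layer in which $\sqrt Q$ passes from $\lambda/2$ to
$\lambda$. Let
\begin{equation*}
S_\lambda=\{[a,b]\in\TT:\lambda^2/4\leq Q[a,b]<\lambda^2\},\qquad
A(\lambda)=\E|S_\lambda|.
\end{equation*}

\begin{lemma}
\label{lem:layer}
If $\rho(\lambda)\geq\ep$, then
\begin{equation*}
A(\lambda)\leq C\Big(T\ell(\lambda)\big(A(\lambda)+A(\lambda/2)\big)\Big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Write $\ell=\ell(\lambda)$. Almost surely, $K$ and $\hat K$ are finite almost
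everywhere on $[-T,T]$. Extend them by $0$ outside this interval, and define
\begin{align*}
D(b)&=\big|\{a:[a,b]\in S_\lambda\cup S_{\lambda/2}\}\big|,\\
M(b)&=\sup_{\delta>0}\frac1\delta\int_{b-\delta}^bK(b')^3\,db',\\
R(b)&=K(b)^2\big(D(b)M(b)\big)^{1/2}.
\end{align*}
Define $\hat D(a)$, $\hat M(a)$ and $\hat R(a)$ symmetrically. The
Hardy--Littlewood maximal inequality gives $\int M^4\leq C\int K^{12}$. Using this
together with Lemma \ref{lem:K}, the Cauchy--Schwarz inequality and Fubini's
theorem, we get
\begin{equation}
\label{eq:DM}
\E\int_{-T}^TK^8M^2\,db\leq CT,\qquad
\E\int_{-T}^TD\,db=A(\lambda)+A(\lambda/2).
\end{equation}
The first two steps below are carried out for a fixed sample path.

\medskip
\noindent\emph{Step 1: A product set carries a fixed part of the mass.}
Fix $[a,b]\in S_\lambda$ with $K(b)$ and $\hat K(a)$ finite. On the two sides of
its cone, consider the sets
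\begin{align*}
F&=\{a'\in[-b,a]:Q[a',b]\geq\lambda^2/16,\ |Z[a',b]|\geq\lambda/K(b)\},\\
\hat F&=\{b'\in[-a,b]:Q[a,b']\geq\lambda^2/16,\ |Z[a,b']|\geq\lambda/\hat K(a)\}.
\end{align*}
Let $\mu$ be the measure with density $q$ on $\LL[a,b]$. Its total mass is
$Q[a,b]\geq\lambda^2/4$. By \eqref{eq:dQ}, its first marginal is
$\partial_aQ[a',b]\,da'$. This marginal gives mass $\lambda^2/16$ to the set where
$Q[a',b]<\lambda^2/16$. By \eqref{eq:K2}, it gives mass at most $\lambda^2/32$ to
the set where $|Z[a',b]|<\lambda/K(b)$. The second marginal satisfies the same
bounds. Hence
\begin{equation}
\label{eq:mass}
\mu(F\times\hat F)\geq\frac{\lambda^2}4
-2\Big(\frac{\lambda^2}{16}+\frac{\lambda^2}{32}\Big)=\frac{\lambda^2}{16}.
\end{equation}

\medskip
\noindent\emph{Step 2: The product set is not too small.}
At each point $[a',b']$ of $\LL[a,b]$, monotonicity gives $Q[a',b']<\lambda^2$. We
can therefore apply \eqref{eq:K3} on both lines through that point, and get
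\begin{equation*}
|Z[a',b']|\leq\lambda\min\big(\hat K(a'),K(b')\big).
\end{equation*}
By \eqref{eq:q} and the assumption $\ep\leq\rho(\lambda)$,
\begin{equation*}
q[a',b']\leq4\rho(\lambda)^2\hat K(a')K(b').
\end{equation*}
Combining this with \eqref{eq:mass} gives
\begin{equation}
\label{eq:product}
\ell^2\leq64\int_F\hat K(a')\,da'\int_{\hat F}K(b')\,db'.
\end{equation}

The monotonicity of $Q$ also shows that $F\subset[a-D(b),a]$. By H\"older's
inequality,
\begin{equation*}
\int_F\hat K(a')\,da'\leq|F|^{2/3}\big(D(b)\hat M(a)\big)^{1/3},
\end{equation*}
and likewise for $\hat F$. Raising \eqref{eq:product} to the power $3/2$, we find
\begin{equation*}
\ell^3\leq C\,|F|\,|\hat F|\,\big(D(b)M(b)\hat D(a)\hat M(a)\big)^{1/2}.
\end{equation*}
By Lemma \ref{lem:average}, $|F|\leq CK(b)^2\Phi$ and
$|\hat F|\leq C\hat K(a)^2\hat\Phi$, where
\begin{equation*}
\Phi=\frac{\partial_bQ[a,b]}{\rho(\lambda)^2}+\Xi(b),\qquad
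\hat\Phi=\frac{\partial_aQ[a,b]}{\rho(\lambda)^2}+\hat\Xi(a).
\end{equation*}
Thus $\ell^3\leq C\,(\hat\Phi R(b))\,(\Phi\hat R(a))$. We have grouped the factors
so that the derivative in $a$ is multiplied by a function of $b$ alone, and vice
versa. It follows that almost everywhere on $S_\lambda$,
\begin{equation}
\label{eq:pointwise}
\ell^{3/2}\leq C\big(\hat\Phi R(b)+\Phi\hat R(a)\big).
\end{equation}

\medskip
\noindent\emph{Step 3: Integration over the layer.}
For fixed $b$, the integral of $\partial_aQ[a,b]$ over
$\{a:[a,b]\in S_\lambda\}$ is at most $\lambda^2$. Therefore
\begin{equation*}
\iint_{S_\lambda}\hat\Phi R(b)\,da\,db\leq\Theta\int_{-T}^TR(b)\,db,
\qquad\Theta=\ell^2+\int_{-T}^T\hat\Xi(a)\,da.
\end{equation*}
Lemma \ref{lem:average} gives $\|\Theta\|_4\leq C\ell^2$. By H\"older's inequality
and \eqref{eq:DM},
\begin{align*}
\E\int_{-T}^T\Theta R\,db
&\leq\big(2T\,\E[\Theta^4]\big)^{1/4}
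\Big(\E\int_{-T}^TK^8M^2db\Big)^{1/4}\Big(\E\int_{-T}^TD\,db\Big)^{1/2}\\
&\leq C\ell^2\,T^{1/2}\big(A(\lambda)+A(\lambda/2)\big)^{1/2}.
\end{align*}
The other term in \eqref{eq:pointwise} has the same bound. Integrating
\eqref{eq:pointwise} over $S_\lambda$, taking expectations and dividing by
$\ell^{3/2}$ proves the lemma.
\end{proof}

\subsection{Proposition \ref{prop:sep}, Conclusion}

Let $\lambda_k=2^{-k}\lambda$, and let $n\geq0$ be the first index with
$\rho(\lambda_n)<\ep$. Since $q\geq\ep^2/8$, we have
$Q[a,b]\geq\ep^2(a+b)^2/16$. So $Q[a,b]<\lambda_n^2$ implies
$a+b<4\ell(\lambda_n)$, and
\begin{equation}
\label{eq:bottom}
\big|\TT\cap\{Q<\lambda_n^2\}\big|\leq8T\ell(\lambda_n).
\end{equation}
In particular, $A(\lambda_n)\leq8T\ell(\lambda_n)$. For $k<n$, Lemma
\ref{lem:layer} implies
\begin{equation*}
A(\lambda_k)\leq CT\ell(\lambda_k)
+\tfrac14\big(A(\lambda_k)+A(\lambda_{k+1})\big).
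\end{equation*}
All of these areas are finite. Summing over $k<n$ and absorbing half of the sum
on the left, we get
$\sum_{k<n}A(\lambda_k)\leq CT\sum_{k\leq n}\ell(\lambda_k)$. Together with
\eqref{eq:bottom} and \eqref{eq:rho-facts}, this gives
\begin{equation*}
\E\big|\TT\cap\{Q<\lambda^2\}\big|\leq CT\,I(\lambda).
\end{equation*}
If $Q<\lambda^2$ at the tip of $\TT$, then $Q<\lambda^2$ on all of $\TT$. Since
$|\TT|=2T^2$, we conclude that for every admissible $(t,x)$,
\begin{equation}
\label{eq:sep-eps}
\PP\big(Q(t,x)<\lambda^2\big)\leq C\,I(\lambda)/t,
\end{equation}
where $C$ does not depend on $\ep$.

It remains to let $\ep\to0$. Identify $W$ with its Brownian sheet. By Lemma
\ref{lem:moments} and Kolmogorov's criterion, the triples $(u_\ep,v_\ep,W)$ are
tight for locally uniform convergence on $[0,\infty)\times\R$. Let $(u,v,W)$ be a
limit in law along some sequence $\ep\to0$. The increments of $W$ after time $t$
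are independent of the triple up to time $t$, and this property passes to the
limit. So $W$ is a white noise for the filtration generated by $(u,v,W)$.

To verify \eqref{eq:mild}, fix $(t,x)$. Let $\Sigma_j(f)$ be the sum of
$f(s,y)W([s,s+1/j]\times[y,y+1/j])$ over the squares of the grid
$j^{-1}\mathbf Z^2$ contained in $\LL(t,x)$. By Lemma \ref{lem:moments} and
\eqref{eq:rho-facts}, the fields $g(v_\ep)$ are bounded and equicontinuous in
$L^2(\PP)$ on this cone. Hence
\begin{equation*}
\big\|v_\ep(t,x)-w(t,x)-\tfrac12\Sigma_j(g(v_\ep))\big\|_2\leq\delta_j+C\ep,
\end{equation*}
where $\delta_j\to0$ and $\delta_j$ does not depend on $\ep$. The expression
inside the norm is a continuous function of $(v_\ep,W)$. By Fatou's lemma, the
corresponding norm for $v$ is at most $\delta_j$. Letting $j\to\infty$ shows that
$v$ is a solution, and the same argument applies to $u$. In Case B, $u$ vanishes
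on admissible cones because $u_\ep$ does.

Finally, $Q(t,x)$ converges in law to
$\frac14\iint_{\LL(t,x)}(g(v)-g(u))^2dy\,ds$. The set $(-\infty,\lambda^2)$ is
open, so \eqref{eq:sep-eps} implies \eqref{eq:sep}. \qed

\subsection{A Rough Coefficient}

We use a series of Takagi--van der Waerden type. Let $r_1,r_2,\ldots$ be positive
numbers such that
\begin{equation}
\label{eq:rj}
\frac{r_j}{r_{j+1}}\in\{16,17,\ldots\},\qquad r_j\leq16^{-j^2},\qquad
\sum_{j=1}^\infty4^{-j}\log\frac1{r_j}<\infty.
\end{equation}
Define
\begin{equation*}
g_0(y)=\sum_{j=1}^\infty4^j\dist(y,r_j\mathbf Z),\qquad
\rho_0(r)=\sum_{j=1}^\infty4^j\min(r,r_j).
\end{equation*}
Then $\rho_0$ is a modulus, $|g_0(y)-g_0(y')|\leq\rho_0(|y-y'|)$, and
$0\leq g_0\leq1$. Summing two geometric series gives
\begin{equation}
\label{eq:rho0}
\rho_0(r)\leq\tfrac43\,4^jr+\tfrac43\,4^{j+1}r_{j+1}\leq7\cdot4^jr
\qquad\text{for }r\geq r_{j+1}.
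\end{equation}

\begin{lemma}
\label{lem:rough}
The function $g_0$ is $\rho_0$-rough, $\int_0^1dr/\rho_0(r)<\infty$, and
$\rho_0(r)\leq C_\gamma r^\gamma$ for every $\gamma\in(0,1)$. If $\rho$ is any
modulus with $I(1)<\infty$, then the $r_j$ can be chosen so that
$\rho_0\leq7\rho$.
\end{lemma}

\begin{proof}
For $r\leq r_j$ we have $\rho_0(r)\geq4^jr$. Therefore
\begin{equation*}
\int_0^{r_1}\frac{dr}{\rho_0(r)}\leq\sum_j4^{-j}\log\frac{r_j}{r_{j+1}}<\infty.
\end{equation*}
The H\"older bound follows from $\min(r,r_j)\leq r^\gamma r_j^{1-\gamma}$ and
\eqref{eq:rj}.

To prove roughness, let $0<h=|z|\leq r_1/4$, and choose $j$ with
$r_{j+1}<4h\leq r_j$. The $j$th term of $g_0$ is affine, with slope $\pm4^j$,
between consecutive multiples of $r_j/2$. The number $d=h+r_{j+1}$ is less than
both $r_j/2$ and $5h$. So every interval of length $10h$ has a subinterval of
length $d$ on which the $j$th term is affine. Choose an interval $J$ of length
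$r_{j+1}$ such that both $J$ and $J+z$ lie in this subinterval.

Average $g_0(y+z)-g_0(y)$ over $y\in J$. The terms with index greater than $j$
have period $r_{j+1}$ and contribute $0$. The $j$th term contributes $\pm4^jh$.
The earlier terms contribute at most $4^jh/3$ in absolute value. So there is a
$y^*\in J$ with
\begin{equation*}
|g_0(y^*+z)-g_0(y^*)|\geq\tfrac23\,4^jh.
\end{equation*}
Let $\delta=16^{-4}$. Then $4\delta h\geq r_{j+5}$. If we move each of $y^*$ and
$z$ by at most $\delta h$, then by \eqref{eq:rho0} this increment changes by at
most
\begin{equation*}
2\rho_0(4\delta h)\leq56\cdot4^{j+4}\delta h\leq\tfrac13\,4^jh.
\end{equation*}
Its absolute value therefore stays above $4^jh/3$. By \eqref{eq:rho0} again,
$4^jh/3\geq\rho_0(4h)/84\geq\rho_0(h)/84$. This proves roughness for any integer
$\kappa\geq\max(16^4,4/r_1)$.

For the last assertion, let $k_j$ be the number of integers $n\geq0$ with
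$\ell(2^{-n})>4^{-j}$. The sequence $k_j$ is nondecreasing, and by
\eqref{eq:rho-facts},
\begin{equation*}
\sum_j4^{-j}k_j\leq\frac43\sum_n\ell(2^{-n})<\infty.
\end{equation*}
So $r_j=2^{-k_j}16^{-j^2}$ satisfies \eqref{eq:rj}. Since $\ell$ is nondecreasing,
we have $\ell(r)\leq4^{-j}$, that is, $4^jr\leq\rho(r)$, for $r\leq r_j$. By
\eqref{eq:rho0}, $\rho_0\leq7\rho$ on each interval $[r_{j+1},r_j]$. The bound
extends to $[r_1,\infty)$, where $\rho_0$ is constant.
\end{proof}

\subsection{Theorem \ref{th:elliptic}, Conclusion}

Choose the $r_j$ so that $\rho_0\leq7\rho$, and let $g=1+g_0/7$. By Lemma
\ref{lem:rough}, $g$ takes values in $[1,2]$, satisfies \eqref{eq:modulus}, and is
H\"older continuous of every order less than $1$. Moreover, Case A holds with the
modulus $\rho_0/7$.

Let $u,v$ be given by Proposition \ref{prop:sep}. Letting $\lambda\to0$ in
\eqref{eq:sep}, we find that almost surely
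\begin{equation}
\label{eq:positive}
\iint_{\LL(t,x)}\big(g(v)-g(u)\big)^2dy\,ds>0
\end{equation}
for all rational $(t,x)$ with $0<t\leq1$. Every cone with $t>0$ contains the cone
of such a point, so \eqref{eq:positive} holds for all $t>0$ and $x\in\R$. This
proves (a).

The first claim in (b) is contained in Proposition \ref{prop:law}. For the second
we use the dual Yamada--Watanabe argument of Engelbert \cite{eng91}. Suppose that
some solution equals $\Psi(W)$ at a point $(t,x)$ with $t>0$, where $\Psi$ is
measurable. By Proposition \ref{prop:law}, the same is true of every solution.
Hence $u(t,x)=\Psi(W)=v(t,x)$ almost surely. But the It\^o isometry and
\eqref{eq:positive} give $\E[(u(t,x)-v(t,x))^2]>0$, a contradiction. \qed

\medskip
The same proof of (a) and (b), with $r_j=16^{-j^2}$ and the modulus $\rho_0$,
applies to the coefficient \eqref{eq:example}.

\section{Proof of Theorem \ref{th:degenerate}}
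\label{sec:degenerate}

Let $u,v$ be given by Case B of Proposition \ref{prop:sep}. Since the data vanish
on an interval, there is an admissible point $(t,x)$, and $u=0$ on $\LL(t,x)$.
Letting $\lambda\to0$ in \eqref{eq:sep} shows that almost surely $v$ does not
vanish identically on $\LL(t,x)$. So $u$ and $v$ have the same noise and different
laws.

If the data vanish everywhere, then all points with $0<t\leq1$ are admissible.
The claim about cones follows by considering rational points, as above. The upper
bound on $\E[v(t,x)^2]$ is \eqref{eq:upper}, applied to $v$ and the zero solution.
For the lower bound, let $C$ be the constant in \eqref{eq:sep}, and take
$c=\min(I(1),1/(2C))$ and $\lambda=Y(ct)$. Then $\lambda\leq1$, and the
probability in \eqref{eq:sep} is at most $1/2$. Therefore
\begin{equation*}
\E\big[v(t,x)^2\big]=\E\bigg[\frac14\iint_{\LL(t,x)}g(v)^2\,dy\,ds\bigg]
\geq\frac12Y(ct)^2,
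\end{equation*}
as required. \qed

\appendix
\section{Proof of Proposition \ref{prop:law}}

We follow the method of Han \cite{han24}, which is based on the generalized
couplings of Kulik and Scheutzow \cite{ks20}. Let $(u,W)$ be any solution, and fix
$T>0$. For $m\geq1$, let $\ep=m^{-2}$, and choose a Lipschitz function $g_\ep$
with $1\leq g_\ep\leq2$ and $|g_\ep-g|\leq\ep$.

\subsection{A Restoring Force}

By Picard iteration there is a continuous adapted field $\tilde u$, with second
moments bounded on $[0,T]\times\R$, such that
\begin{equation*}
\tilde u(t,x)=w(t,x)+\frac12\iint_{\LL(t,x)}g_\ep(\tilde u)\,dW
+\frac{m^2}2\iint_{\LL(t,x)}(u-\tilde u)\,dy\,ds.
\end{equation*}
Let $U=u-\tilde u$ and $f=g(u)-g_\ep(\tilde u)$. Write
$G_0(t,x)=\frac12\one(|x|\leq t)$, and let $*$ denote space-time convolution. Then
\begin{equation}
\label{eq:linear}
U=G_0*(f\dot W)-m^2G_0*U.
\end{equation}

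Let $G_m$ be the fundamental solution of $\partial_t^2-\partial_x^2+m^2$. It
satisfies $G_m=G_0-m^2G_0*G_m$, and its Fourier transform in $x$ is
$\sin(t\sqrt{m^2+\xi^2})/\sqrt{m^2+\xi^2}$. By Plancherel's theorem,
$\int G_m(t,x)^2dx\leq1/(2m)$. The stochastic Fubini theorem
\cite[Theorem 2.6]{wal86} shows that $G_m*(f\dot W)$ solves \eqref{eq:linear}. By
Gronwall's lemma, it equals $U$.

Put $\Delta=\sup_{t\leq T,\,x\in\R}\E[U(t,x)^2]$. Jensen's inequality gives
$\E[f^2]\leq C\Delta^\gamma+2\ep^2$, so the It\^o isometry yields
$\Delta\leq Cm^{-1}(\Delta^\gamma+m^{-4})$. Hence
\begin{equation*}
\Delta\leq C\big(m^{-1/(1-\gamma)}+m^{-5}\big).
\end{equation*}
Since $\gamma>3/4$, we have $m^4\Delta\to0$ as $m\to\infty$.

\subsection{Removing the Force}

Let $h_0=m^2U\one_{\LL(T,0)}/g_\ep(\tilde u)$, so that $\E\iint h_0^2\to0$. Let
$\tau$ be the first time $t$ at which $\int_0^t\int h_0^2\,dy\,ds=1$, and set
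$h=h_0\one(t\leq\tau)$. Then $\PP(\tau\leq T)\to0$.

Since $\iint h^2\leq1$, Girsanov's theorem \cite[Theorem 10.14]{dz92} shows that
$\tilde W=W+h\,dx\,dt$ is a white noise under the equivalent probability measure
\begin{equation*}
d\tilde\PP=\exp\Big(-\iint h\,dW-\frac12\iint h^2\,dx\,dt\Big)\,d\PP.
\end{equation*}
This density has mean $1$ and tends to $1$ in probability. So $\tilde\PP\to\PP$ in
total variation.

Under $\tilde\PP$, let $\bar u$ be the strong solution of \eqref{eq:wave} with
coefficient $g_\ep$ and noise $\tilde W$. The field $\tilde u$ satisfies the same
equation on $\LL(T,0)$ up to time $\tau$. As $g_\ep$ is bounded and Lipschitz,
Gronwall's lemma shows that $\bar u=\tilde u$ there.

Take finitely many points $(t_i,x_i)\in\LL(T,0)$ and bounded Borel sets $B_i$, and
consider the vector
\begin{equation*}
\big(\bar u(t_i,x_i),\tilde W(B_i)\big)_i.
\end{equation*}
Its law $\nu_m$ under $\tilde\PP$ does not depend on the solution $(u,W)$ with
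which we started. Under $\PP$, it converges in probability to
$(u(t_i,x_i),W(B_i))_i$. Since $\tilde\PP\to\PP$ in total variation, the law of
the latter vector is $\lim_m\nu_m$. As $T$ was arbitrary, this determines the law
of $(u,W)$. \qed

\begin{thebibliography}{GLMNS17}

\bibitem[Bar82]{bar82}
M.~T. Barlow, \emph{One dimensional stochastic differential equations with no
strong solution}, J. London Math. Soc. (2) \textbf{26} (1982), 335--347.

\bibitem[CW75]{cw75}
R.~Cairoli and J.~B. Walsh, \emph{Stochastic integrals in the plane}, Acta Math.
\textbf{134} (1975), 111--183.

\bibitem[DPZ92]{dz92}
G.~Da~Prato and J.~Zabczyk, \emph{Stochastic equations in infinite dimensions},
Cambridge University Press, Cambridge, 1992.

\bibitem[Eng91]{eng91}
H.~J. Engelbert, \emph{On the theorem of T.~Yamada and S.~Watanabe}, Stochastics
Stochastics Rep. \textbf{36} (1991), 205--216.

\bibitem[GLMNS17]{glmns17}
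A.~Gomez, J.~J. Lee, C.~Mueller, E.~Neuman, and M.~Salins, \emph{On uniqueness
and blowup properties for a class of second order SDEs}, Electron. J. Probab.
\textbf{22} (2017), arXiv:1702.07419.

\bibitem[Han24]{han24}
Y.~Han, \emph{Stochastic wave equation with H\"older noise coefficient:
well-posedness and small mass limit}, J. Funct. Anal. \textbf{286} (2024),
arXiv:2305.04068.

\bibitem[Han26]{han26}
Y.~Han, \emph{Weak uniqueness for the stochastic heat equation with nondegenerate
diffusion: the full H\"older regime}, preprint (2026), arXiv:2611.07310.

\bibitem[HCR26]{hcr26}
E.~Hess-Childs and K.~Rowan, \emph{Sharp pathwise nonuniqueness for additive
SDEs}, preprint (2026), arXiv:2604.23883.

\bibitem[KS20]{ks20}
A.~Kulik and M.~Scheutzow, \emph{Well-posedness, stability and sensitivities for
stochastic delay equations: a generalized coupling approach}, Ann. Probab.
\textbf{48} (2020), 3041--3076.

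\bibitem[LM19]{lm19}
K.~Lin and C.~Mueller, \emph{Can the stochastic wave equation with strong drift
hit zero?}, Electron. J. Probab. \textbf{24} (2019).

\bibitem[LXY26]{lxy26}
P.-S. Li, J.~Xiong, and X.~Yang, \emph{Pathwise uniqueness for the stochastic
heat equation with a $3/4$-H\"older diffusion coefficient}, preprint (2026),
arXiv:2611.26544.

\bibitem[MMP14]{mmp14}
C.~Mueller, L.~Mytnik, and E.~Perkins, \emph{Nonuniqueness for a parabolic SPDE
with $\frac34-\varepsilon$-H\"older diffusion coefficients}, Ann. Probab.
\textbf{42} (2014), 2032--2112.

\bibitem[MP11]{mp11}
L.~Mytnik and E.~Perkins, \emph{Pathwise uniqueness for stochastic heat equations
with H\"older continuous coefficients: the white noise case}, Probab. Theory
Related Fields \textbf{149} (2011), 1--96.

\bibitem[RY99]{ry99}
D.~Revuz and M.~Yor, \emph{Continuous martingales and Brownian motion}, third
ed., Springer-Verlag, Berlin, 1999.

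\bibitem[Wal86]{wal86}
J.~B. Walsh, \emph{An introduction to stochastic partial differential equations},
\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV, Lecture Notes in Math.
1180, Springer-Verlag, 1986, pp.~265--439.

\bibitem[YW71]{yw71}
T.~Yamada and S.~Watanabe, \emph{On the uniqueness of solutions of stochastic
differential equations}, J. Math. Kyoto Univ. \textbf{11} (1971), 155--167.

\end{thebibliography}

\end{document}
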